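# A Renegotiation-Proof Folk Theorem For Repeated Games With Three Or More Players

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the payoffs that three or more patient players can sustain in a repeated game when they are free to renegotiate. An equilibrium is weakly renegotiation-proof if none of its continuation payoffs Pareto dominates another. Farrell and Maskin characterized the resulting payoffs for two players and showed that the requirement can exclude much of the folk theorem. We prove that with three or more players it excludes nothing in the limit: every interior point of the feasible and individually rational set is a weakly renegotiation-proof equilibrium payoff. The result has three further features. First, it uses no transfers, communication, public randomization or observation of mixed actions. Second, it holds under perfect monitoring and under generic imperfect public monitoring with enough signals. Third, among $n$ players, at least $\lfloor (n-1)/2\rfloor$ lose strictly from any switch between two different continuation payoffs, which is optimal for odd $n$. We also show that generic games with perfect monitoring have an exactly efficient weakly renegotiation-proof equilibrium, extending a two-player theorem of Evans and Maskin to any number of players.

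## I. Introduction

Repeated games explain how self-interested players can keep an agreement that no outside party enforces. By the folk theorem, patient players can sustain essentially any feasible and individually rational payoff, whether they observe each other's actions [1] or only a sufficiently informative public signal [2]. The equilibria in these theorems rely on punishments, which often hurt every player. If the players can agree on an equilibrium at the start, they may also agree to cancel such a punishment when its time comes.

The standard minimal response to this objection is *weak renegotiation-proofness* (WRP), due to Farrell and Maskin [3] and, under the name internal consistency, to Bernheim and Ray [4]. It requires that no continuation payoff of the equilibrium be better for everyone than another. For two players with perfect monitoring, its effect is well understood. Apart from boundary cases, a feasible and individually rational payoff is WRP for patient players exactly when each player can be held below it by a stage profile that leaves the opponent no worse off [3], [5]. This allows cooperation in the prisoner's dilemma [6] but is very restrictive in other games. Evans and Maskin [7] showed that generic two-player games nevertheless have an efficient WRP equilibrium. Kivinen and Kuzmics [8] recently extended the two-player characterization to infinite action sets, and games with side payments are treated in [9], [10].

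Much less is known for three or more players. The two-player argument uses the fact that the worst continuation payoff for one player must be the best for the other, and this fails when there is a third player. Existing works study particular games, such as oligopolies [11], [12] and environmental agreements [13], under restrictions on the strategies or variants of the concept. To our knowledge, the WRP payoffs of general games with three or more players have not been characterized, even under perfect monitoring.

Imperfect monitoring adds a further difficulty. Continuation payoffs must then move after ordinary signals, so an equilibrium typically has infinitely many of them, and every pair must be unranked. The method of [2], [14] draws them from a convex set with nonempty interior, which always contains ranked pairs.

In this paper, we prove that the full folk theorem holds in WRP equilibria as soon as there are three players. We construct a self-generating set, in the sense of Abreu, Pearce and Stacchetti [15], from finitely many small discs placed around a circle. The circle lies in a plane along which every movement harms about half of the players. The discs carry the incentives, and noise that no single player can bias moves the continuation payoff from one disc to another. Table I compares the result with earlier ones.

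**Table I. Results On Renegotiation In Infinitely Repeated Games.**

| | Players | Stage game | Monitoring | Conclusion |
|---|---|---|---|---|
| [3], [5] | 2 | Finite | Perfect | Characterization, often restrictive |
| [7] | 2 | Generic finite | Perfect | An efficient WRP payoff exists |
| [10] | 2 | With side payments | Perfect | Characterization |
| [11]–[13] | Many | Particular | Perfect | Conditions for cooperation |
| This paper | $\ge 3$ | Finite, full-dimensional | Perfect or imperfect | Full folk theorem |
| This paper | $\ge 3$ | Generic finite | Perfect | An efficient WRP payoff exists |

Section II sets up the model, and Section III defines the renegotiation problem. Section IV states the solution. Section V shows by an example that both the third player and mixed actions are needed, and Section VI concludes. Complete proofs of the theorems are in the appendices.

## II. Model For Repeated Interaction

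The set of players is $\mathcal N=\{1,\dots,n\}$. Player $i$ has a finite action set $A_i$ with $|A_i|\ge2$, and $A=\prod_iA_i$. A profile $a\in A$ gives the expected payoff vector $u(a)\in\mathbb R^n$. It also generates a public signal $y$ from a finite set $Y$, with probability $\rho(y|a)$. *Perfect monitoring* is the case in which $Y=A$ and the signal equals the profile played. A mixed profile $\alpha\in\prod_i\Delta(A_i)$ consists of independent private randomizations, and $u$ and $\rho$ extend to it multilinearly.

The game is played at times $t=0,1,\dots$ with a common discount factor $\delta\in(0,1)$. A public strategy maps each finite sequence of signals to a mixed action. A profile $\sigma$ of public strategies has payoff
$$U(\sigma)=(1-\delta)\,\mathbb E_\sigma\sum_{t\ge0}\delta^tu(a^t).$$
It is a *perfect public equilibrium* (PPE) if its continuation $\sigma|_h$ is a Nash equilibrium after every public history $h$. Under perfect monitoring, this is subgame perfection.

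The feasible set is $V=\operatorname{conv}u(A)$. The minmax payoff of player $i$ is $\underline v_i=\min_{\alpha_{-i}}\max_{a_i}u_i(a_i,\alpha_{-i})$. Every PPE payoff lies in
$$V^*=\{v\in V: v_i\ge\underline v_i\text{ for all }i\}.$$

Throughout, $|\cdot|$ applied to a vector is the Euclidean norm, $e_i$ is the $i$th unit vector, and $w'\gg w$ means that $w'_i>w_i$ for all $i$.

## III. Formulation of The Renegotiation Problem

### A. Renegotiation-Proof Equilibria

Let $W(\sigma)$ be the set of payoffs $U(\sigma|_h)$ over all public histories $h$, including the empty history and those off the equilibrium path.

**Definition 1 (Weak Renegotiation-Proofness [3], [4]).** A PPE $\sigma$ is WRP if there are no $w,w'\in W(\sigma)$ with $w'\gg w$.

With many players, a single objector may not be able to stop a renegotiation. We therefore work with a stronger requirement.

**Definition 2 ($m$-Renegotiation-Proofness).** Let $m\ge1$. A PPE $\sigma$ is $m$-renegotiation-proof if, for all distinct $w,w'\in W(\sigma)$, we have $w'_i<w_i$ for at least $m$ players $i$. The set of payoffs of such equilibria is denoted by $\mathcal V_m(\delta)$.

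Every $m$-renegotiation-proof equilibrium is WRP. The definition also excludes Pareto improvements that leave some players indifferent.

### B. The Characterization Problem

We seek the limit of $\mathcal V_m(\delta)$ as $\delta\to1$, for $m$ as large as possible.

If $2m>n$, Definition 2 cannot hold for both orders of a pair $w\ne w'$. Then $W(\sigma)$ is a singleton, and $\mathcal V_m(\delta)$ contains only stage-game Nash payoffs. We solve the problem for all $m$ up to
$$m^*\triangleq\left\lfloor\frac{n-1}{2}\right\rfloor,$$
which is positive exactly when $n\ge3$. For odd $n$, these two cases cover every $m$. For even $n\ge4$, they leave out only $m=n/2$, which we do not settle.

## IV. Solving The Renegotiation Problem

We begin with a general condition under which a payoff can be sustained against renegotiation. We then verify this condition on the whole interior of $V^*$, and finally pass to payoffs on the Pareto boundary. In this section $n\ge3$.

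### A. Construct The Renegotiation-Proof Equilibrium

As in [14], we describe incentives by normalized continuation rewards.

**Definition 3 (Enforcement).** A mixed profile $\alpha$ and a function $x:Y\to\mathbb R^n$ *enforce* $z\in\mathbb R^n$ if, for all $i$ and $a_i$,
$$u_i(a_i,\alpha_{-i})+\sum_y\rho(y|a_i,\alpha_{-i})\,x_i(y)\le z_i,\tag{1}$$
with equality whenever $\alpha_i(a_i)>0$.

Let $M_i(\alpha)$ be the $|A_i|\times|Y|$ matrix with rows $\rho(\cdot|a_i,\alpha_{-i})$. Let $M(\alpha)$ be the matrix obtained by stacking $M_1(\alpha),\dots,M_n(\alpha)$.

**Definition 4 (Rich Profile).** A mixed profile $\alpha$ is *rich* if it satisfies both of the following.

- *Condition 1:* there is $\theta\in\mathbb R^Y$, with distinct nonzero entries, such that $M(\alpha)\theta=0$.
- *Condition 2:* there are sets $Y_1,\dots,Y_n\subseteq Y$, with no signal in more than two of them, such that for each $i$ the columns of $M_i(\alpha)$ indexed by $Y_i$ span its column space.

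Condition 1 supplies a random number whose mean no single player can change, in the spirit of jointly controlled lotteries [16]. Condition 2 supplies enough free parameters to meet the incentive constraints exactly.

Let $\mathcal E$ be the set of $v\in\mathbb R^n$ with the following property: for every $\lambda\in\mathbb R^n\setminus\{0\}$, some pair $(\alpha,x)$ with $\alpha$ rich enforces $v$ and satisfies
$$\lambda\cdot x(y)<0\quad\text{for all }y\in Y.\tag{2}$$
Apart from richness, this is the strict form of the half-space condition of Fudenberg and Levine [14]. It makes no reference to renegotiation.

**Theorem 1.** For every compact $K\subseteq\mathcal E$, there are $\underline\delta<1$ and $C<\infty$ such that the following holds for all $\delta\in(\underline\delta,1)$. Each $v\in K$ is the payoff of an $m^*$-renegotiation-proof equilibrium whose continuation payoffs all lie within $C(1-\delta)$ of $v$.

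*Proof (outline; details in Appendix A).* Condition (2) allows the normalized continuation payoff to be kept in a large ball. Points of a ball can be ranked, so we replace the ball by a fine finite net. We then spread copies of the net points, far apart, around a much larger circle. Since $n\ge3$, the circle can be chosen so that every chord has at least $m^*$ positive and $m^*$ negative coordinates.

After each signal, play must move to a copy of the net point that the incentives call for. By Condition 1, adding a multiple of $\theta(y)$ along the tangent of the circle changes no incentives. We arrange the copies so that some multiple reaches a suitable copy for all signals at once. Finally, we enlarge each copy to a small disc, and use Condition 2 to cancel the remaining errors. ∎

*Remark 1.* In these equilibria, a proposal to switch to a different continuation payoff receives at most $n-m^*=\lfloor n/2\rfloor+1$ votes, even if indifferent players vote for it.

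### B. Quantify The Set of Renegotiation-Proof Payoffs

The row space of every $M_i(\alpha)$ contains $\rho(\cdot|\alpha)$. Hence the rank of $M(\alpha)$ is at most
$$r^*\triangleq1+\sum_i(|A_i|-1).$$

**Definition 5 (Regular Monitoring).** A profile $\alpha$ is *regular* if $M(\alpha)$ has rank $r^*$ and Condition 1 holds. The monitoring is *regular* if, for every player $i$ and action $a_i$, there is a regular profile in which $i$ plays $a_i$ with probability one.

**Proposition 1.** The monitoring is regular if the vectors $\rho(\cdot|a)$, $a\in A$, are linearly independent. In particular, perfect monitoring is regular. Moreover, if $|Y|\ge r^*+1$, the monitoring is regular for all $\rho$ outside a closed set of measure zero.

The first part also covers the case in which each player's action is observed through its own independent noisy channel of full row rank. The proposition is proved in Appendix B. We can now state the main result.

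**Theorem 2.** Suppose that $n\ge3$, the monitoring is regular, and $V^*$ has nonempty interior. Then $\operatorname{int}V^*\subseteq\mathcal E$. Consequently, every compact subset of $\operatorname{int}V^*$ is contained in $\mathcal V_{m^*}(\delta)$ for all $\delta$ close enough to $1$. Both $\mathcal V_{m^*}(\delta)$ and the set of WRP payoffs converge to $V^*$ in the Hausdorff distance as $\delta\to1$.

*Proof (outline; details in Appendix B).* Regularity is the nonvanishing of a polynomial. It therefore holds densely among the profiles in which one player's action is pure and the others mix fully. The matroid union theorem shows that such regular profiles are rich. Enforcement on hyperplanes, as in [2], then gives (2) in every direction. ∎

*Remark 2.* Regular monitoring is stronger than the pairwise rank conditions of [2]. We do not claim Theorem 2 under those conditions alone.

No rank condition is needed if the signal contains some pure noise. For any monitoring structure, define
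$$k(\lambda)=\sup\{\lambda\cdot v:\ v\text{ is enforced by some }(\alpha,x)\text{ with }\lambda\cdot x(y)\le0\text{ for all }y\},$$
and let $V^{\rm FL}=\{v:\lambda\cdot v\le k(\lambda)\text{ for all }\lambda\ne0\}$. By [14, Theorem 3.1], every PPE payoff at every discount factor lies in $V^{\rm FL}$.

**Corollary 1.** Suppose that $Y=Y^\circ\times\{1,\dots,n\}$, where the second component is uniform and independent of the actions and of the first component. Then every compact subset of $\operatorname{int}V^{\rm FL}$ lies in $\mathcal V_{m^*}(\delta)$ for all $\delta$ close enough to $1$. Hence, if $V^{\rm FL}$ has nonempty interior, WRP payoffs and PPE payoffs have the same limit.

*Proof.* Number the elements of $Y^\circ$ as $1,2,\dots$, and put $\phi=(1,\dots,n-1,-n(n-1)/2)$. The entries of $\phi$ are distinct, sum to zero, and have absolute values in $[1,n^2)$. Thus $\theta(j,l)=n^{2j}\phi_l$ satisfies Condition 1 at every profile. The sets $Y_i=Y^\circ\times\{i\}$ satisfy Condition 2. So every profile is rich.

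Let $v\in\operatorname{int}V^{\rm FL}$ and $\lambda\ne0$. Since $\lambda\cdot v<k(\lambda)$, some $(\alpha,x)$ with $\lambda\cdot x(y)\le0$ enforces a payoff $v'$ with $\lambda\cdot v'>\lambda\cdot v$. Then $(\alpha,x+v-v')$ enforces $v$ and satisfies (2). Hence $v\in\mathcal E$, and Theorem 1 applies. ∎

In Corollary 1 the two components of the signal arrive together, so there is no opportunity to renegotiate between them.

### C. Achieve Exact Pareto Efficiency

Theorem 2 gives payoffs arbitrarily close to the Pareto boundary. Under perfect monitoring, we can reach the boundary itself.

Say that the payoffs are in *general position* if, for every nonempty $S\subseteq\mathcal N$, the vectors $(u_i(a))_{i\in S}$ of any $|S|+1$ distinct profiles are affinely independent. This holds for all $u$ outside a closed set of measure zero.

**Theorem 3.** Suppose that $n\ge3$ and monitoring is perfect.

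1. Let $V$ have nonempty interior, and let $F$ be the face of $V$ that maximizes $\lambda\cdot v$ for some $\lambda\gg0$. Suppose that no player's payoff is constant on $F$. Then every $v\gg\underline v$ in the relative interior of $F$ belongs to $\mathcal V_1(\delta)$ for all $\delta$ close enough to $1$.
2. If the payoffs are in general position, some Pareto efficient point of $V$ belongs to $\mathcal V_1(\delta)$ for all $\delta$ close enough to $1$.

*Proof (outline; details in Appendix C).* On the equilibrium path, the players alternate among pure profiles with payoffs in $F$. A deviation starts one of $n$ equilibria from Theorem 1. Each has its continuation payoffs in a small cluster near its own point of $F$, and different points of $F$ are unranked. For the second part, a game in general position has either a suitable face or an efficient stage-game Nash equilibrium. ∎

*Remark 3.* The second part is the counterpart, for $n\ge3$, of the theorem of Evans and Maskin [7].

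## V. An Illustrative Example

Let $A_i=\{0,1\}$, with perfect monitoring. Player $i$ receives $1$ if everyone chooses $1$, receives $-1$ if $i$ is the only player who chooses $0$, and receives $0$ otherwise.

Each minmax payoff is $0$. The set $V$ is the simplex with vertices $(1,\dots,1),-e_1,\dots,-e_n$, which contains the origin in its interior. Hence $\operatorname{int}V^*$ is a nonempty subset of $(0,1)^n$. For $n\ge3$, Theorem 2 shows that each of its points is a WRP payoff for patient players. The conclusion changes completely if there are two players or if mixing is forbidden.

**Proposition 2.** In this game, for every $\delta$:

1. if $n=2$, the only WRP payoffs are $(0,0)$ and $(1,1)$;
2. for any $n\ge2$, no pure-strategy WRP equilibrium has its payoff in $(0,1)^n$.

*Proof.* For the first part, we apply the necessity argument of [3] in our model. Let $\sigma$ be WRP and let $\overline W$ be the closure of $W(\sigma)$. No two points of $\overline W$ are strictly ranked. Among the points of $\overline W$ with the smallest first coordinate, let $p$ have the largest second coordinate. Then $w_1\ge p_1$ and $w_2\le p_2$ for all $w\in\overline W$.

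Take continuation equilibria whose payoffs converge to $p$ and whose first mixed profiles converge to some $\alpha$. Let $\pi=\alpha_2(1)$. Player 1 obtains the stage payoff $\pi$ by choosing $1$, and $u_2(\alpha)\le\pi$. In the limit,
$$p_1\ge(1-\delta)\pi+\delta p_1,\qquad p_2\le(1-\delta)\pi+\delta p_2 .$$
So $p_2\le\pi\le p_1$, and $w_2\le w_1$ throughout $\overline W$. By symmetry $\overline W$ lies on the diagonal, and hence is a single point. This point must be a stage-game Nash payoff. Those payoffs are $(0,0)$ and $(1,1)$, and both are WRP by repetition.

For the second part, write $v=(1-\delta)u(a)+\delta w$, where $a$ is the first profile and $w$ the next continuation payoff. Let $v\in(0,1)^n$. If everyone chooses $1$ in $a$, then $u(a)\gg v$, so $v\gg w$. Otherwise $v\gg u(a)$, so $w\gg v$. Both cases violate Definition 1. ∎

## VI. Conclusion

We characterized the weakly renegotiation-proof payoffs of patient players in full-dimensional games with three or more players. Under perfect or regular imperfect monitoring, their limit is the entire feasible and individually rational set. This remains true when any $\lfloor n/2\rfloor+2$ players can impose a renegotiation. Generic games with perfect monitoring also have exactly efficient WRP equilibria. The restrictions found by Farrell and Maskin are thus particular to two players. In larger games of this kind, restrictions must come from elsewhere, such as impatience, a ban on mixing, or comparisons between different equilibria.

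## Appendix A: Proof of Theorem 1

### A. Preliminaries

We use the following standard result [15], [17, Proposition 7.3.1].

**Lemma 1 (Self-generation).** Let $W\subset\mathbb R^n$ be bounded. Suppose that each $w\in W$ admits a mixed profile $\alpha$ and a function $w':Y\to W$ such that, for all $i$ and $a_i$,
$$(1-\delta)u_i(a_i,\alpha_{-i})+\delta\sum_y\rho(y|a_i,\alpha_{-i})\,w'_i(y)\le w_i,$$
with equality whenever $\alpha_i(a_i)>0$. Then each $w\in W$ is the payoff of a PPE $\sigma$ with $W(\sigma)\subseteq W$.

The equilibrium plays $\alpha$ in state $w$ and moves to state $w'(y)$ after signal $y$. Its continuation payoff always equals its current state, which gives the last inclusion.

The next lemma is where we use $n\ge3$.

**Lemma 2.** There are a two-dimensional subspace $\Pi\subset\mathbb R^n$ and $\varepsilon\in(0,1)$ such that every nonzero vector in
$$\mathcal C\triangleq\{d\in\mathbb R^n:\operatorname{dist}(d,\Pi)\le\varepsilon|d|\}$$
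has at least $m^*$ positive and at least $m^*$ negative coordinates.

*Proof.* Let $\Pi$ be spanned by $(\cos(2\pi i/n))_{i\in\mathcal N}$ and $(\sin(2\pi i/n))_{i\in\mathcal N}$, which are independent for $n\ge3$. A nonzero $d\in\Pi$ has the form $d_i=s\cos(2\pi i/n-\varphi)$ with $s>0$. Any open half circle contains at least $m^*$ of $n$ equally spaced points. So $d$ has the required signs.

The vectors with the required signs form an open set, invariant under positive scaling. This set contains the unit circle of $\Pi$, which is compact. It therefore contains every unit vector sufficiently close to $\Pi$. ∎

Two facts follow directly from (1).

- (E1) Enforcement is preserved when the same constant vector is added to $z$ and to every $x(y)$.
- (E2) Enforcement depends on $x$ only through the vectors $M_i(\alpha)x_i$, $i\in\mathcal N$.

### B. Reduction To A Set That Does Not Depend On The Discount Factor

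**Proposition 3.** For each $v^\circ\in\mathcal E$, there are a nonempty compact set $Q\subset\mathbb R^n$ and $\kappa>0$ such that:

- (Q1) $q-q'\in\mathcal C$ for all $q,q'\in Q$;
- (Q2) every $z$ within distance $\kappa$ of $v^\circ+Q$ is enforced by some $(\alpha,x)$ with $x(Y)\subseteq Q$.

We first deduce Theorem 1. By (E1), we may translate $Q$ so that $0\in Q$. Put $\beta=(1-\delta)/\delta$ and $\bar q=\max_{q\in Q}|q|$. Suppose that $|v-v^\circ|\le\kappa/2$, $\delta\ge1/2$ and $\beta\bar q\le\kappa/2$. Let $W=v+\beta Q$.

Take $w=v+\beta q\in W$. The point $z=v+q/\delta=v+q+\beta q$ is within $\kappa$ of $v^\circ+Q$. Let $(\alpha,x)$ enforce it as in (Q2), and put $w'(y)=v+\beta x(y)\in W$. Multiplying (1) by $1-\delta$ and adding $\delta v_i$ gives
$$(1-\delta)u_i(a_i,\alpha_{-i})+\delta\sum_y\rho(y|a_i,\alpha_{-i})\,w'_i(y)\le(1-\delta)z_i+\delta v_i=w_i,$$
with equality on the support of $\alpha_i$.

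By Lemma 1, $v\in W$ is the payoff of a PPE $\sigma$ with $W(\sigma)\subseteq W$. By (Q1) and Lemma 2, $\sigma$ is $m^*$-renegotiation-proof. Its continuation payoffs lie within $2\bar q(1-\delta)$ of $v$. These conclusions hold uniformly on a neighborhood of $v^\circ$, and finitely many such neighborhoods cover $K$. This proves Theorem 1, given Proposition 3.

### C. A Coloring Lemma

The following lemma determines the order in which the discs are placed around the circle.

**Lemma 3.** Let $\{\theta^\ell\}$ be a finite family of vectors in $\mathbb R^Y$, each with distinct nonzero entries. Let $\Gamma$ be a nonempty finite set and let $\eta'>0$. There are a periodic map $\chi:\mathbb Z\to\Gamma$ and an integer $H$ with the following property. For every $\ell$, every $k\in\mathbb Z$ and every $g:Y\to\Gamma$, there are $t\in\mathbb R$ and $\nu:Y\to\mathbb Z$ such that, for all $y$,
$$|\nu(y)|\le H,\qquad|\nu(y)-t\theta^\ell(y)|\le\eta',\qquad\chi(k+\nu(y))=g(y).\tag{3}$$

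*Proof.* Rescale each $\theta^\ell$ so that its entries, and the differences between its entries, have absolute value at least $3$. Let $\Theta$ be an integer bounding all entries in absolute value, and let $D$ be a large integer.

By Dirichlet's simultaneous approximation theorem, for each $\ell$ there are an integer $t^\ell\in[1,D^{|Y|}]$ and integers $\nu^\ell(y)$ with
$$|\nu^\ell(y)-t^\ell\theta^\ell(y)|\le1/D\quad\text{for all }y.$$
For fixed $\ell$, the rescaling ensures that the $\nu^\ell(y)$ are distinct and nonzero. Put
$$J=\lfloor\eta'D\rfloor,\qquad H=J\,(\Theta D^{|Y|}+1),\qquad p=2H+1.$$
For each $j=1,\dots,J$, the pair $(t,\nu)=(jt^\ell,j\nu^\ell)$ satisfies the first two conditions in (3).

Fix $\ell$ and let $S_j=\{j\nu^\ell(y):y\in Y\}$. If $S_j$ meets $S_{j'}$, then $j'=j\nu^\ell(y)/\nu^\ell(y')$ for some $y,y'$. So each $S_j$ meets at most $|Y|^2$ of these sets, counting itself. A greedy choice gives at least $J/|Y|^2$ pairwise disjoint sets $S_j$. Their elements lie in $[-H,H]$, so they remain distinct modulo $p$.

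Color the residues modulo $p$ independently and uniformly from $\Gamma$. Fix $\ell$, $k$ and $g$. Each selected $j$ satisfies the last condition in (3) with probability $|\Gamma|^{-|Y|}$, and these events are independent. Hence all of them fail with probability at most
$$\exp\big(-J\,|Y|^{-2}\,|\Gamma|^{-|Y|}\big).$$
This bound decreases exponentially in $D$, while the number of triples $(\ell,\,k\bmod p,\,g)$ grows polynomially in $D$. For large $D$, the union bound gives a coloring that works for every triple. ∎

### D. Proof of Proposition 3

Each constant below depends only on those chosen before it.

**Step 1: Keeping the rewards in a ball.** Inequality (2) persists under small changes of $\lambda$, and the unit sphere is compact. So there are finitely many pairs $(\alpha^\ell,x^\ell)$ that enforce $v^\circ$, with each $\alpha^\ell$ rich, and a constant $c>0$ such that
$$\min_\ell\max_y\lambda\cdot x^\ell(y)\le-2c\quad\text{for every unit vector }\lambda.$$
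Let $\theta^\ell$ satisfy Condition 1 at $\alpha^\ell$. Put $\bar x=\max_{\ell,y}|x^\ell(y)|$ and $R=\max\{\bar x+c,\ \bar x^2/(2c)\}$. Let $B$ be the closed ball of radius $R$ about the origin. We claim that
$$\text{for each }r\in B\text{ there is }\ell\text{ with }|r+x^\ell(y)|\le R-c\text{ for all }y.\tag{4}$$

Write $r=s\lambda$ with $|\lambda|=1$ and $0\le s\le R$, and take the index $\ell$ for this $\lambda$. Then $|r+x^\ell(y)|^2\le s^2-4cs+\bar x^2$. The right side is convex in $s$ and is at most $(R-c)^2$ at both $s=0$ and $s=R$. This proves (4).

**Step 2: Planes that absorb errors.** We claim that there are subspaces $P^\ell_y\subseteq\mathcal C$ and a constant $\Lambda\ge1$ with the following property. For each $\ell$ and each $f:Y\to\mathbb R^n$, there is $\xi:Y\to\mathbb R^n$ such that, for all $y$ and $i$,
$$\xi(y)\in P^\ell_y,\qquad|\xi(y)|\le\Lambda\max_{y'}|f(y')|,\qquad M_i(\alpha^\ell)\xi_i=M_i(\alpha^\ell)f_i.\tag{5}$$

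Fix $\ell$ and take the sets $Y_i$ of Condition 2. For each $y$, choose two distinct players who include every $i$ with $y\in Y_i$. Let $G_y$ be a linear isometry from $\mathbb R^2$ onto the coordinate plane of these two players. Let $G$ be a linear isometry from $\mathbb R^2$ onto $\Pi$. For $s\in\mathbb R$, define the linear map
$$\Phi_s:(\mathbb R^2)^Y\to\prod_i\operatorname{im}M_i(\alpha^\ell),\qquad\Phi_s(\zeta)=\big(M_i(\alpha^\ell)\xi_i\big)_{i},\quad\text{where }\xi(y)=(G_y+sG)\zeta(y).$$

When $s=0$, we can obtain every $\xi$ whose $i$th coordinate is supported on $Y_i$ for each $i$. So $\Phi_0$ is onto, by Condition 2. Some maximal minor of $\Phi_s$ is therefore a nonzero polynomial in $s$. Choose $s\ge1+1/\varepsilon$ at which it does not vanish, so that $\Phi_s$ is onto.

Let $P^\ell_y$ be the image of $G_y+sG$. A vector $d=(G_y+sG)\zeta$ satisfies $\operatorname{dist}(d,\Pi)\le|\zeta|$ and $|d|\ge(s-1)|\zeta|$. Hence $P^\ell_y\subseteq\mathcal C$. A linear right inverse of $\Phi_s$ gives (5). Since there are finitely many $\ell$, one constant $\Lambda$ serves for all.

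**Step 3: The set $Q$.** Put
$$\eta=\frac{c}{6\Lambda},\qquad L=4(R+c)\Big(1+\frac1\varepsilon\Big).$$
Let $B_0\subset B$ be a finite set such that every point of $B$ is within $\eta$ of $B_0$. Let $\Gamma$ be the finite set of pairs $(r,P)$ in which $r\in B_0$ and $P$ is one of the subspaces $P^\ell_y$.

Apply Lemma 3 with $\eta'=\eta/L$ to obtain $\chi$ and $H$, and write $\chi(k)=(r_k,P_k)$. Choose a multiple $T$ of the period of $\chi$ with $T\ge\max\{2,\ \pi H^2L/\eta\}$.

Take a circle in $\Pi$ of circumference $TL$, and hence of radius $\varrho=TL/(2\pi)$. For $k\in\mathbb Z$, let $\gamma(k)$ be its point at arc length $kL$ from a fixed starting point, and let $\tau_k$ be the forward unit tangent there. By Taylor's formula, for every integer $\nu$ with $|\nu|\le H$,
$$|\gamma(k+\nu)-\gamma(k)-\nu L\tau_k|\le\frac{(\nu L)^2}{2\varrho}\le\eta.\tag{6}$$
If $k\not\equiv k'\pmod T$, then
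$$|\gamma(k)-\gamma(k')|\ge2\varrho\sin(\pi/T)\ge\frac{2L}{\pi}\ge\frac L2.\tag{7}$$

Define
$$Q_k=\{\gamma(k)+r_k+\xi:\ \xi\in P_k,\ |\xi|\le c/2\},\qquad Q=\bigcup_{k\in\mathbb Z}Q_k.$$
Since $Q_{k+T}=Q_k$, the set $Q$ is a finite union of closed discs, and so is compact.

**Step 4: Verification of (Q1).** Two points of the same disc $Q_k$ differ by an element of $P_k\subseteq\mathcal C$.

Now let $q\in Q_k$ and $q'\in Q_{k'}$ with $k\not\equiv k'\pmod T$. Then $q-q'$ is within $2(R+c)$ of $\gamma(k)-\gamma(k')\in\Pi$. By (7) and the choice of $L$,
$$|q-q'|\ge\frac L2-2(R+c)=\frac{2(R+c)}{\varepsilon}\ge\frac{\operatorname{dist}(q-q',\Pi)}{\varepsilon}.$$
Hence $q-q'\in\mathcal C$.

**Step 5: Verification of (Q2).** Let $\kappa=c/2$, and let $z$ be within $\kappa$ of $v^\circ+Q$. For some $k$,
$$z=v^\circ+\gamma(k)+r_k+d,\qquad|d|\le c.$$
Choose $\ell$ for $r_k$ as in (4). Then $r_k+d+x^\ell(y)\in B$ for every $y$, so there is $r(y)\in B_0$ with
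$$|r_k+d+x^\ell(y)-r(y)|\le\eta.\tag{8}$$
Apply (3) to $\ell$, $k$ and $g(y)=(r(y),P^\ell_y)$, and let $t$ and $\nu$ be the result. Define
$$x^*(y)=\gamma(k)+r_k+d+x^\ell(y)+t\theta^\ell(y)L\tau_k,\qquad\hat x(y)=\gamma(k+\nu(y))+r(y).$$

The pair $(\alpha^\ell,x^\ell)$ enforces $v^\circ$, and $M(\alpha^\ell)\theta^\ell=0$. So $(\alpha^\ell,x^*)$ enforces $z$, by (E1) and (E2). By (8), (3) and (6),
$$|x^*(y)-\hat x(y)|\le\eta+L\,|t\theta^\ell(y)-\nu(y)|+\eta\le3\eta.$$

Apply (5) to $f=x^*-\hat x$. We obtain $\xi(y)\in P^\ell_y$ with $|\xi(y)|\le3\eta\Lambda=c/2$. Put $x=\hat x+\xi$. Then $M_i(\alpha^\ell)x_i=M_i(\alpha^\ell)x^*_i$ for all $i$, so $(\alpha^\ell,x)$ enforces $z$. Since $\chi(k+\nu(y))=(r(y),P^\ell_y)$, we have $x(y)\in Q_{k+\nu(y)}$ for every $y$. This proves (Q2). ∎

## Appendix B: Proofs of Proposition 1 and Theorem 2

### A. Regularity As A Polynomial Condition

Let $\mathcal F\subset\mathbb R^Y$ consist of the unit vectors $e_y$ and the differences $e_y-e_{y'}$ with $y\ne y'$. A real vector space is not a finite union of proper subspaces. So Condition 1 holds exactly when no $f\in\mathcal F$ is orthogonal to all of $\ker M(\alpha)$, that is, when no $f\in\mathcal F$ lies in the row space of $M(\alpha)$.

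Append $f$ to $M(\alpha)$ as an extra row, and let $\psi_f(\rho,\alpha)$ be the sum of the squares of the minors of order $r^*+1$. Since $\operatorname{rank}M(\alpha)\le r^*$, the profile $\alpha$ is regular exactly when $\psi_f(\rho,\alpha)\ne0$ for all $f\in\mathcal F$.

We repeatedly use the following fact. On a product of simplices, a polynomial that is not identically zero vanishes only on a closed set of measure zero.

### B. Proof of Proposition 1

At a pure profile $b$, the rows of $M(b)$ are the vectors $\rho(\cdot|a)$ for the $r^*$ profiles $a$ that differ from $b$ in at most one coordinate.

Suppose that all the $\rho(\cdot|a)$ are independent, so that every $M(b)$ has rank $r^*$. Fix $i$, $a_i$ and $f\in\mathcal F$. We find a pure $b$ with $b_i=a_i$ and $\psi_f(\rho,b)\ne0$.

If $f$ is outside the span of the $\rho(\cdot|a)$, any $b$ with $b_i=a_i$ works. Otherwise, the unique expansion of $f$ has a nonzero coefficient at some profile $a'$. Since $n\ge3$, we can choose $b$ with $b_i=a_i$ that differs from $a'$ in two other coordinates. Then $f$ is not in the row space of $M(b)$.

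Thus no $\psi_f(\rho,(a_i,\alpha_{-i}))$ vanishes identically in $\alpha_{-i}$. Some $\alpha_{-i}$ makes all of them nonzero, which proves the first claim.

Now let $|Y|\ge r^*+1$. Choose $\theta$ with distinct nonzero entries of both signs. The hyperplane $\theta^\perp$ contains a strictly positive vector, so it has a basis of probability vectors. Given a pure $b$, choose $\rho$ so that the $r^*$ distinct rows of $M(b)$ belong to this basis. Then $b$ is regular. Hence no $\psi_f(\cdot,b)$ vanishes identically in $\rho$. Outside a closed set of measure zero, every pure profile is therefore regular. ∎

### C. Regular Profiles With Enough Mixing Are Rich

**Lemma 4.** A regular profile in which at least $n-1$ players mix with full support is rich.

*Proof.* We must verify Condition 2. We use the following consequence of the matroid union theorem [18, Chapter 42]. Matroids on a finite set $S$, with rank functions $\operatorname{rk}_1,\dots,\operatorname{rk}_n$, have pairwise disjoint bases if and only if
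$$\sum_i\big(\operatorname{rk}_i(S)-\operatorname{rk}_i(X)\big)\le|S\setminus X|\quad\text{for all }X\subseteq S.\tag{9}$$
Take $S=Y\times\{1,2\}$. In the $i$th matroid, represent both copies of $y$ by column $y$ of $M_i(\alpha)$. Pairwise disjoint bases then give the sets $Y_i$ of Condition 2.

Let $\mathcal R_i$ be the row space of $M_i(\alpha)$, and let $\mu=\rho(\cdot|\alpha)$, which lies in every $\mathcal R_i$. Since $M(\alpha)$ has rank $r^*$, we have $\dim\mathcal R_i=|A_i|$, and the quotients $\mathcal R_i/\langle\mu\rangle$ are independent subspaces of $\mathbb R^Y/\langle\mu\rangle$.

Given $X$, let $Z$ be the set of signals with neither copy in $X$. Let $\mathcal R_i(Z)$ consist of the vectors of $\mathcal R_i$ that vanish outside $Z$. Then $|S\setminus X|\ge2|Z|$ and $\operatorname{rk}_i(S)-\operatorname{rk}_i(X)=\dim\mathcal R_i(Z)$. So (9) follows once we show that $\sum_i\dim\mathcal R_i(Z)\le2|Z|$.

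Suppose first that $\mu$ does not vanish outside $Z$. If $f_i\in\mathcal R_i(Z)$ and $\sum_if_i=0$, then each $f_i$ is a multiple of $\mu$ that vanishes outside $Z$, and hence is zero. The spaces $\mathcal R_i(Z)$ are thus independent, and their dimensions sum to at most $|Z|$.

Suppose next that $\mu$ vanishes outside $Z$. Independence of the quotients gives
$$\sum_i\big(\dim\mathcal R_i(Z)-1\big)\le|Z|-1,\tag{10}$$
where every term is nonnegative. If player $i$ mixes with full support, then $\mu$ is a strictly positive combination of the nonnegative rows of $M_i(\alpha)$. All these rows vanish outside $Z$, so $\dim\mathcal R_i(Z)=|A_i|\ge2$. At least $n-1$ players do so, and (10) gives $n\le|Z|$. Using (10) again,
$$\sum_i\dim\mathcal R_i(Z)\le|Z|-1+n\le2|Z|.\qquad∎$$

### D. Enforcement In Every Direction

Assume regular monitoring. By Subsection A and Lemma 4, for each $i$ there is a dense set $O_i$ of fully mixed $\alpha_{-i}$ such that $(a_i,\alpha_{-i})$ is regular and rich for every $a_i$.

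At a regular $\alpha$, each player $j$ admits $h_j\in\mathbb R^Y$ with
$$\sum_y\rho(y|a_j,\alpha_{-j})\,h_j(y)=u_j(\alpha)-u_j(a_j,\alpha_{-j})\ \text{ for all }a_j,\qquad M_l(\alpha)h_j=0\ \text{ for }l\ne j.\tag{11}$$
Indeed, the image of $M(\alpha)$ lies in the space of arrays $(f_l(a_l))_{l,a_l}$ whose averages $\sum_{a_l}\alpha_l(a_l)f_l(a_l)$ are the same for all $l$. That space has dimension $r^*$, so it equals the image. The array prescribed in (11) has all averages zero.

Fix $v\in\operatorname{int}V^*$ and $\lambda\ne0$.

*Case 1: $\lambda$ has at least two nonzero coordinates.* Since $v\in\operatorname{int}V$, some pure $a$ has $\lambda\cdot u(a)>\lambda\cdot v$. Choose $\alpha=(a_1,\alpha_{-1})$ with $\alpha_{-1}\in O_1$, so close to $a$ that $\lambda\cdot u(\alpha)>\lambda\cdot v$. For each $j$, choose $d^j\in\lambda^\perp$ with $d^j_j=1$. This is possible because $\lambda$ is not parallel to $e_j$. Put
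$$x(y)=v-u(\alpha)+\sum_jh_j(y)\,d^j.$$
By (11), every constraint (1) holds with equality for $z=v$. Also $\lambda\cdot x(y)=\lambda\cdot(v-u(\alpha))<0$.

*Case 2: $\lambda$ is a multiple of $e_i$.* We have $\underline v_i<v_i<\max_au_i(a)$. So the continuous function $\alpha_{-i}\mapsto\max_{a_i}u_i(a_i,\alpha_{-i})$ takes values on both sides of $v_i$, and it also does so on $O_i$. Hence we can choose $\alpha_{-i}\in O_i$ and a pure best reply $a_i$ such that $\alpha=(a_i,\alpha_{-i})$ satisfies $\lambda\cdot u(\alpha)>\lambda\cdot v$. Put
$$x(y)=v-u(\alpha)+\sum_{j\ne i}h_j(y)\,e_j.$$
For $j\ne i$, the constraints (1) hold with equality, by (11). For player $i$, they hold because $x_i$ is the constant $v_i-u_i(\alpha)$ and $a_i$ is a best reply. Again $\lambda\cdot x(y)=\lambda\cdot(v-u(\alpha))<0$.

Thus $\operatorname{int}V^*\subseteq\mathcal E$, and Theorem 1 gives the claim about compact subsets. Finally, $V^*$ is compact, equals the closure of its interior, and contains every PPE payoff. This gives the Hausdorff convergence. ∎

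## Appendix C: Proof of Theorem 3

### A. Payoffs On An Efficient Face

We use a lemma of Fudenberg and Maskin [19], in the form of [17, Lemma 3.7.2]. For every $\epsilon>0$ and all $\delta$ close enough to $1$, each $v\in V$ is the payoff of a sequence of pure profiles whose continuation payoffs all lie within $\epsilon$ of $v$. If $v\in F$, every profile in the sequence must maximize $\lambda\cdot u(a)$, so all these continuation payoffs lie in $F$.

Let $v$ be as in the first part of the theorem. No coordinate is constant on $F$, and $v$ is in its relative interior. So there are distinct points $f^1,\dots,f^n\in F$ with $f^i\gg\underline v$ and $f^i_i<v_i$.

Since $\lambda\gg0$, the difference of two distinct points of $F$ has both a positive and a negative coordinate. This property survives small perturbations. Each $f^i$ is a limit of points of $\operatorname{int}V^*$. We can therefore choose $v^1,\dots,v^n\in\operatorname{int}V^*$ and $\epsilon>0$ such that, with $v^0=v$:

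- if $|w-v^j|\le\epsilon$ and $|w'-v^l|\le\epsilon$ with $j\ne l$, then $w-w'$ has both a positive and a negative coordinate;
- $v^i_i\le v_i-2\epsilon$ for every player $i$.

By Proposition 1 and Theorems 1 and 2, for large $\delta$ there are $1$-renegotiation-proof equilibria $\sigma^i$ with payoff $v^i$ and with all continuation payoffs within $\epsilon$ of $v^i$. Let the players follow the pure sequence for $v$. At the first departure from it, they switch permanently to $\sigma^i$, where $i$ is the deviator with the smallest index.

A deviation from the sequence gains at most $2(1-\delta)\max_{i,a}|u_i(a)|$ in the current period and loses at least $\delta\epsilon$ afterwards. For large $\delta$, the profile is therefore subgame perfect.

Two distinct continuation payoffs either both lie in $F$, or both belong to the same $W(\sigma^i)$, or lie in different balls of the above family. In each case their difference has coordinates of both signs. This proves the first part.

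### B. Games In General Position

General position implies that each $u_i$ is injective on $A$. Since $|A|\ge n+1$, it also implies that $V$ has nonempty interior. Repeating a stage-game Nash equilibrium is always $1$-renegotiation-proof. So it suffices to find either an efficient stage-game Nash payoff or a point to which the first part applies.

*Case 1: no $v\in V$ satisfies $v\gg\underline v$.* Let $w$ be a stage-game Nash payoff. Since $w\ge\underline v$, no point of $V$ strictly dominates $w$. By separation, $w$ maximizes $\lambda\cdot v$ over $V$ for some nonzero $\lambda\ge0$. Let $S$ be the support of $\lambda$.

The vectors $(u_i(a))_{i\in S}$ of the maximizing profiles lie in one hyperplane of $\mathbb R^S$. By general position, there are at most $|S|$ of them and they are affinely independent. Hence a maximizer in $V$ is determined by its coordinates in $S$. Any $w'\in V$ with $w'\ge w$ is a maximizer that agrees with $w$ on $S$, so $w'=w$. Thus $w$ is Pareto efficient.

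*Case 2: some $v\in V$ satisfies $v\gg\underline v$.* Let $v^\circ$ maximize $\prod_i(v_i-\underline v_i)$ over $V^*$. Then $v^\circ\gg\underline v$. By the first-order condition, $v^\circ$ maximizes $\lambda\cdot v$ over $V$ for $\lambda_i=1/(v^\circ_i-\underline v_i)$.

Let $\Omega$ be the set of all $\lambda\gg0$ for which $v^\circ$ is a maximizer. It is nonempty and relatively closed in the open positive orthant.

Suppose that $v^\circ$ is the unique maximizer for every $\lambda\in\Omega$. Then $v^\circ=u(a^\circ)$ is a vertex of $V$, and $\Omega$ is also open. So $\Omega$ is the whole open orthant. Letting $\lambda\to e_i$ shows that $a^\circ$ maximizes every $u_i$. Hence $a^\circ$ is an efficient stage-game Nash equilibrium.

Otherwise, for some $\lambda\in\Omega$, the maximizing face $F$ contains $v^\circ$ and has at least two vertices. No player's payoff is constant on $F$, because each $u_i$ is injective. Points in the relative interior of $F$ close to $v^\circ$ are efficient and satisfy $v\gg\underline v$. The first part applies to them. ∎
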